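\documentclass{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\br}{\overline}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Mod}{Mod}

\begin{document}
\title{Geometric definition of quasiconformality and squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an orientation-preserving planar homeomorphism is $K$-quasiconformal if and only if it maps every square to a quadrilateral of modulus at most $K$. This settles the borderline case of the problem, going back to Gehring and V\"ais\"al\"a, of which rectangles detect quasiconformality. Squares in two fixed directions already force quasiconformality, while squares in one direction do not. The proof turns a bound on squares into open sets that have bounded eccentricity both in the domain and in the range, so that a criterion of Ntalampekos applies. As a result, the squares need to be tested only in a sequence of uncentered annuli around each point, and a $\mathit{CNED}$ set of points may be ignored.
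\end{abstract}

\maketitle

\section{Introduction}

\subsection{A definition of quasiconformality by squares}
In all statements below, $\Omega\subset \C$ is open and $f\colon\Omega\to\C$ is an orientation-preserving topological embedding. A \textit{quadrilateral} $Q$ is a closed Jordan region with two disjoint closed boundary arcs, called its \textit{marked sides}. Let $\Gamma(Q)$ be the family of paths that have one endpoint on each marked side and otherwise lie in the interior of $Q$. According to the \textit{geometric} definition \cite{LV}, the map $f$ is $K$-quasiconformal if
\begin{equation}\label{eq:geometric}
\Mod \Gamma(f(Q))\leq K\Mod\Gamma(Q)
\end{equation}
for every quadrilateral $Q\subset\Omega$, where $\Mod$ is the conformal modulus.

By a \textit{square} we mean a closed Euclidean square in which a pair of opposite sides is marked. For a square $Q\subset \Omega$ we have $\Mod\Gamma(Q)=1$, and we set
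$$M_f(Q)=\Mod\Gamma(f(Q)).$$
Marking the other pair of sides replaces $M_f(Q)$ by its reciprocal.

Gehring and V\"ais\"al\"a \cite{GV} proved in 1961 that it is enough to test \eqref{eq:geometric} on rectangles. Smaller families of rectangles were studied by Hinkkanen \cite{Hin}. Whether it is enough to test \eqref{eq:geometric} on \textit{squares} has, to our knowledge, remained open. The closest recent work that we know is that of Chrontsios Garitsis and Hinkkanen \cite{CH}, who find a large disk inside each quadrilateral of bounded modulus. A related question of Hubbard, on the shapes of images of equilateral triangles, was answered by Ackermann, Ha\"issinsky, and Hinkkanen \cite{AHH}.

The square is a borderline shape. Consider a rectangle that is not a square. There are finitely many similar copies of it such that every path across the annulus $\{1<|z|<2\}$ has a subpath joining the long sides within one of them. By subadditivity, a bound for these copies controls the modulus of the image of the annulus. Every non-constant path also crosses a square, built on its bounding box. However, it may do so with no room to spare, and the reduction to finitely many squares breaks down. The passage from squares to longer rectangles is also the central difficulty in the Russo--Seymour--Welsh theory of percolation \cite{Rus,SW}.

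An elementary example shows that the difficulty is real. Take orthogonal coordinates $(\xi,\zeta)$ whose axes make an angle $\pi/4$ with the usual ones, and let
\begin{equation}\label{eq:example}
f(\xi,\zeta)=(\varphi(\xi),\zeta),
\end{equation}
where $\varphi$ is an increasing homeomorphism of $\R$. If the sides of a square $Q$ are parallel to the usual axes, then one of its diagonals lies on a line $\{\zeta=\zeta_0\}$. Reflection in this line commutes with $f$ and exchanges the two markings of $Q$, so $M_f(Q)=1$. Yet $f$ is not quasiconformal when $\varphi$ is singular.

We show that squares nevertheless suffice, with no loss in the constant.

\begin{theorem}\label{thm:squares}
Let $K\geq1$. The map $f$ is $K$-quasiconformal if and only if $M_f(Q)\leq K$ for every square $Q\subset \Omega$.
\end{theorem}

In fact, one additional direction rules out every map such as \eqref{eq:example}. Fix $\theta\in(0,\pi/2)$. We call a square \textit{admissible}, with either marking, if one of its sides is parallel to $1$ or to $e^{i\theta}$.

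\begin{theorem}\label{thm:two}
Suppose that $M_f(Q)\leq K$ for every admissible square $Q\subset\Omega$. Then $f$ is $K'$-quasiconformal, where $K'$ depends only on $K$ and $\theta$. If $K=1$, then $f$ is conformal.
\end{theorem}

No regularity of $f$ beyond continuity is assumed in these theorems. Both are derived from Theorem \ref{thm:main} below.

\subsection{Exceptional sets for the definition by squares}
Heinonen and Koskela \cite{HK} discovered that the metric definition of quasiconformality has to be checked only along a sequence of scales at each point. Kallunki and Koskela \cite{KK} added exceptional sets. Ntalampekos \cite{Nta1} then freed the definition from balls: it suffices that each point lie in arbitrarily small open sets $U$ such that $U$ and $f(U)$ both have bounded eccentricity. His proof rests on his egg-yolk covering lemma. It permits an exceptional set $A$ of class $\mathit{CNED}$. This means that the modulus of the paths joining two disjoint non-empty continua in $\C$ is unchanged if one keeps only the paths that meet $A$ in countably many points.

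This is the idea that we use. Images of squares may have long thin tentacles, so we do not try to show that they are round. Instead, we use the squares in an annulus to construct another set that is round on both sides of the map. This leads to the following pointwise quantity.

\begin{definition}
The \textit{square distortion} $S_f(x)$ of $f$ at $x\in\Omega$ is the infimum of the numbers $K\geq 1$ for which there are arbitrarily small open disks $B$ such that $x\in B$, $\br{2B}\subset\Omega$, and
$$M_f(Q)\leq K\quad\textrm{for every admissible square $Q\subset 2B\setminus\br B$.}$$
If there is no such number, then $S_f(x)=\infty$.
\end{definition}

Here $2B$ is the disk concentric with $B$ of twice the radius. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $A,G\subset\Omega$, where $A$ is $\mathit{CNED}$ and at least one of $G$ and $f(G)$ has area zero. Suppose that $S_f\leq K$ on $\Omega\setminus(A\cup G)$ and $S_f<\infty$ on $G$. Then $f$ is $K'$-quasiconformal, where $K'$ depends only on $K$ and $\theta$.
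\end{theorem}

Sets of $\sigma$-finite length are $\mathit{CNED}$ \cite{Nta2}. Among compact sets the class cannot be enlarged, since a compact planar set that is not $\mathit{CNED}$ is not removable \cite{Nta3}. For Theorems \ref{thm:squares} and \ref{thm:two} alone, where every scale is available, a classical covering argument could replace the criterion of \cite{Nta1}. Theorem \ref{thm:main} uses that criterion in full. We also obtain an infinitesimal form of Theorem \ref{thm:squares}.

\begin{corollary}\label{cor:infinitesimal}
The map $f$ is $K$-quasiconformal if and only if, for every $x\in\Omega$,
$$\lim_{\delta\to0}\,\sup\{M_f(Q): \textrm{$Q\subset\Omega$ is a square},\ x\in Q,\ \diam Q<\delta\}\leq K.$$
\end{corollary}

The new ingredients are two lemmas in Section \ref{sec:crossings}. The first says that if many disjoint polygonal arcs crowd into a disk, then three of their subarcs pass through a common square, which may be very small. The second says that if these arcs are shortest paths in disjoint polygons, then the outer two trap the middle polygon, so that \textit{all} paths along it cross the square. In Section \ref{sec:proof} we apply this to polygons that carry path families whose images have large modulus. The second lemma is strictly planar, and we make no claim about cubes in higher dimensions.

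\section{The three-crossings lemma}\label{sec:crossings}

The angle $\theta$ stays fixed. The two orthogonal coordinate systems whose first axes point in the directions $1$ and $e^{i\theta}$ are called the two \textit{frames}. An \textit{arc} is an injective non-constant path, and we identify it with its trace.

\subsection{Paths passing through squares}
Given a square $Q$, choose orthogonal coordinates $(x,y)$ in which $Q=[a,b]\times[c,d]$ and the marked sides are vertical. We say that a path \textit{passes through} $Q$ if it is contained in $\R\times(c,d)$ and meets both $\{x<a\}$ and $\{x>b\}$. Such a path meets $Q$. The condition is preserved under uniformly small perturbations of the path and under small translations of $Q$.

The next lemma is the only place where quasiconformality requires two directions.

\begin{lemma}\label{lem:pass}
Let $\alpha$ be a non-constant path and $\delta>0$. Then a subpath of $\alpha$ passes through an admissible square of diameter less than $\delta$.
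\end{lemma}

\begin{proof}
Replacing $\alpha$ by a non-constant subpath, we may assume that its diameter is less than $\delta/2$. Suppose that the bounding rectangle of some subpath, in one of the two frames, has side lengths $w>h\geq0$. Take a concentric square in that frame with side length in $(h,w)$, and mark the sides perpendicular to the long direction of the rectangle. The subpath passes through this square, whose diameter is less than $\sqrt2\, w<\delta$.

It remains to exclude the possibility that, in both frames, every subpath has a bounding rectangle with equal sides. Let $\ell_1,\ell_2>0$ be the side lengths for $\alpha$ itself in the two frames, and write $\alpha=(x,y)$ in the first frame. Choose a shortest interval $[s,t]$ on which the oscillation of $x$ equals $\ell_1$. The oscillation of $y$ on $[s,t]$ is also $\ell_1$. On each proper closed subinterval, the oscillations of $x$ and $y$ are equal and less than $\ell_1$. Hence both functions attain their maximum and minimum over $[s,t]$ at the endpoints, that is,
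$$|x(t)-x(s)|=|y(t)-y(s)|=\ell_1.$$
Thus the vector $\alpha(t)-\alpha(s)$ has length $\sqrt2\,\ell_1$ and is diagonal in the first frame. Since $0<\theta<\pi/2$, it is not diagonal in the second frame. One of its coordinates in the second frame therefore exceeds $\ell_1$ in absolute value, so $\ell_2>\ell_1$. Exchanging the frames gives $\ell_1>\ell_2$, a contradiction.
\end{proof}

\subsection{Counting arcs}
Let $T$ be a union of finitely many pairwise disjoint polygonal arcs. Define $n(T)$ to be the largest integer $n$ such that, for some $r>0$, some closed disk of radius $10r$ contains $n$ pairwise disjoint subarcs of $T$, each of diameter at least $r$.

This number is finite. Indeed, each edge of $T$ meets such a disk in length at most $20r$, so $n(T)$ is at most $20$ times the number of edges.

\begin{lemma}[Three-crossings lemma]\label{lem:three}
There is an integer $n_0=n_0(\theta)$ with the following property. If $n(T)>n_0$, then three pairwise disjoint subarcs of $T$ pass through one and the same admissible square $Q$, where $\diam Q\leq \frac1{100}\diam T$.
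\end{lemma}

Lemma \ref{lem:pass} is not uniform over all paths, but it is uniform over a compact family. We obtain compactness by working at a location and scale where $n(T)$ is attained. There, most arcs cannot be very tortuous, since otherwise a smaller disk would be even more crowded. The construction of a parametrization from a bound on tortuosity is due to Aizenman and Burchard \cite{AB}; we include it for completeness.

\begin{proof}
Let $n=n(T)$. Translations and dilations preserve admissibility. So we may assume that $\br B(0,10)$ contains pairwise disjoint subarcs $\alpha_1,\dots,\alpha_n$ of $T$, each of diameter at least $1$. In particular, $\diam T\geq1$.

For each integer $k\geq0$, cut $\alpha_i$ into consecutive non-degenerate subarcs of diameter exactly $2^{-k}$, except that the last one may have smaller diameter. We call them the \textit{$k$-pieces} of $\alpha_i$ and denote their number by $p_k(i)$. The first piece has diameter exactly $2^{-k}$. Thus the odd-numbered pieces of diameter exactly $2^{-k}$ form a pairwise disjoint family with at least $p_k(i)/3$ members.

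The disk $\br B(0,10)$ is covered by at most $C4^k$ disks of radius $2^{-k}$, where $C$ is an absolute constant. An arc of diameter $2^{-k}$ that meets one of them lies in the concentric disk of radius $10\cdot 2^{-k}$. By the definition of $n(T)$, each of these larger disks contains at most $n$ pairwise disjoint such subarcs of $T$. Therefore
$$\sum_{i=1}^n p_k(i)\leq 3C4^k n \qquad\textrm{and so}\qquad \sum_{i=1}^n\sum_{k\geq0}8^{-k}p_k(i)\leq 6Cn.$$
Consequently, at least $n/2$ of the indices $i$ satisfy
\begin{equation}\label{eq:tortuosity}
p_k(i)\leq 12C\,8^k\quad\textrm{for all $k\geq0$.}
\end{equation}

Fix such an index. Let $\mu_k$ be the probability measure on $\alpha_i$ that gives mass $1/p_k(i)$ to each $k$-piece and is proportional to length on it. The probability measure $\mu=\sum_{k\geq0}2^{-k-1}\mu_k$ has no atoms and has full support in $\alpha_i$. Hence we may parametrize $\alpha_i$ over $[0,1]$ by $\mu$-measure. By \eqref{eq:tortuosity}, each $k$-piece has $\mu$-measure at least $16^{-k}/(24C)$. A subarc of smaller measure contains no $k$-piece, so it lies in the union of at most two consecutive ones. Thus $\alpha=\alpha_i$ satisfies
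\begin{equation}\label{eq:equicontinuous}
|\alpha(s)-\alpha(t)|\leq 2^{1-k}\quad\textrm{whenever $k\geq0$ and $|s-t|<\frac{16^{-k}}{24C}$.}
\end{equation}

Let $\mathcal K$ be the set of all paths $\alpha\colon[0,1]\to\br B(0,10)$ of diameter at least $1$ that satisfy \eqref{eq:equicontinuous}. This set does not depend on $T$, and it is compact in the uniform norm by the Arzel\`a--Ascoli theorem. For a square $Q$, the paths having a subpath that passes through $Q$ form an open set. By Lemma \ref{lem:pass} and compactness, there are admissible squares $Q_1,\dots,Q_m$ of diameter less than $1/100$, depending only on $\theta$, such that every path in $\mathcal K$ has a subpath passing through one of them.

Set $n_0=4m$. If $n>n_0$, then more than $2m$ of the arcs $\alpha_i$ belong to $\mathcal K$. Three of them have subarcs passing through the same $Q_l$.
\end{proof}

\subsection{Shortest paths in polygons}
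A \textit{polygon} is a closed Jordan region bounded by finitely many line segments. Two distinct points of a polygon are joined in it by a shortest path, which is a polygonal arc. We count the endpoints of such an arc among its vertices.

\begin{lemma}\label{lem:trap}
Let $P_1,\dots,P_N$ be pairwise disjoint polygons, and let $\gamma_j$ be a shortest path in $P_j$ between distinct points $p_j,q_j\in P_j$. Let $Q$ be a square such that the two lines containing its marked sides avoid the vertices of all $P_j$ and all $\gamma_j$. Suppose that three pairwise disjoint subarcs of $\gamma_1\cup\dots\cup\gamma_N$ pass through $Q$. Then there is an index $j$ such that every path in $P_j$ from $p_j$ to $q_j$ has a subpath in $\Gamma(Q)$.
\end{lemma}

\begin{proof}
Write $Q=[a,b]\times[c,d]$, with vertical marked sides, and let $S=[a,b]\times\R$. We call the components of $P_j\cap\partial S$ the \textit{chords} of $P_j$. Since $\partial S$ avoids the vertices, the chords are finitely many pairwise disjoint crosscuts of $P_j$. They divide $P_j$ into closed \textit{cells}, and the graph whose vertices are the cells and whose edges are the chords is a tree. The cells contained in $S$ are exactly the components of $P_j\cap S$.

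The path $\gamma_j$ meets each chord at most once. Otherwise, being shortest, it would contain the segment between two points of that chord, and then $\partial S$ would contain a vertex of $\gamma_j$. Moreover, $\gamma_j$ crosses $\partial S$ transversally whenever it meets it. So $\gamma_j$ determines a walk in the tree that uses no edge twice. Such a walk visits no vertex twice. It follows that distinct components of $\gamma_j\cap S$ lie in distinct components of $P_j\cap S$.

Each of the three given subarcs contains a component of some $\gamma_j\cap S$ that joins the two boundary lines of $S$. These components $\alpha_1,\alpha_2,\alpha_3$ are disjoint crosscuts of $S$ contained in $[a,b]\times(c,d)$. Number them from bottom to top. Let $j$ be the index with $\alpha_2\subset\gamma_j$, and let $W$ be the component of $P_j\cap S$ containing $\alpha_2$. By the previous paragraph and the disjointness of the polygons, $W$ meets neither $\alpha_1$ nor $\alpha_3$. Since $W$ is connected, it lies above $\alpha_1$ and below $\alpha_3$ in $S$. Hence
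\begin{equation}\label{eq:trapped}
W\subset[a,b]\times(c,d).
\end{equation}

Each chord $\sigma\subset W$ divides $P_j$ into two closed regions. Let $P_\sigma$ be the one that does not contain $W$. The regions $P_\sigma$ are pairwise disjoint, $P_\sigma\cap W=\sigma$, and together with $W$ they cover $P_j$. Let $P^-$ be the union of the $P_\sigma$ with $\sigma\subset\{x=a\}$, and let $P^+$ be the union of those with $\sigma\subset\{x=b\}$. The path $\gamma_j$ enters $W$ through a chord on one line, leaves through a chord on the other line, and meets each of these chords once. After interchanging $p_j$ and $q_j$ if necessary, we therefore have $p_j\in P^-$ and $q_j\in P^+$.

Now let $\beta$ be any path in $P_j$ from $p_j$ to $q_j$. Let $t$ be the first time at which $\beta$ is in $P^+$, and let $s<t$ be the last earlier time at which it is in $P^-$. On $(s,t)$ the path lies in $W$ and avoids all chords. Also, $\beta(s)\in W\cap\{x=a\}$ and $\beta(t)\in W\cap\{x=b\}$. By \eqref{eq:trapped}, we have $\beta|_{[s,t]}\in\Gamma(Q)$.
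\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Preliminaries}
A ring domain $R\subset\C$ with non-degenerate complementary components is conformally equivalent to an annulus $\{1<|w|<\rho\}$, and we write $m(R)=\log\rho$. We use the following classical facts.
\begin{enumerate}[label=(M\arabic*)]
\item\label{m:basic} Modulus is conformally invariant. If every path of $\Gamma_1$ has a subpath in $\Gamma_2$, then $\Mod\Gamma_1\leq\Mod\Gamma_2$. The radial segments of a sector of angle $\omega$ in $\{\rho_0\leq|w|\leq\rho_1\}$ form a family of modulus $\omega/\log(\rho_1/\rho_0)$.
\item\label{m:teich} There is an increasing function $\tau$, with $\tau(t)\to0$ as $t\to0$, such that
$$m(R)\leq\tau\left(\frac{|w_2-w_0|}{|w_1-w_0|}\right)$$
whenever the ring domain $R$ separates two distinct points $w_0,w_1$ from $w_2$ and $\infty$. This is Teichm\"uller's modulus theorem \cite[Section II.1]{LV}.
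\item\label{m:rado} If topological embeddings $g_k$ of a quadrilateral $Q$ converge uniformly to a topological embedding $g$, then $\Mod\Gamma(g_k(Q))\to\Mod\Gamma(g(Q))$. This follows from Rad\'o's theorem on the uniform convergence of Riemann maps \cite[Theorem 2.11]{Pom}.
\end{enumerate}

The \textit{eccentricity} $E(U)$ of a bounded open set $U$ is the infimum of the numbers $H\geq1$ such that $D\subset U\subset HD$ for some open disk $D$. The \textit{eccentric distortion} $E_f(x)$ is the infimum of the numbers $H\geq 1$ such that $x$ lies in open sets $U\subset\Omega$ of arbitrarily small diameter with $E(U)\leq H$ and $E(f(U))\leq H$. We need the planar case of the following result.

\begin{theorem}[{Ntalampekos \cite[Theorem 1.3]{Nta1}}]\label{thm:eccentric}
Let $A,G\subset\Omega$, where $A$ is $\mathit{CNED}$ and at least one of $G$ and $f(G)$ has area zero. If $E_f\leq H$ on $\Omega\setminus(A\cup G)$ and $E_f<\infty$ on $G$, then $f$ is quasiconformal, with a constant depending only on $H$.
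\end{theorem}

\subsection{Bounded square distortion implies bounded eccentric distortion}
The next theorem carries the main estimate.

\begin{theorem}\label{thm:egg}
Let $B$ be an open disk with $\br{2B}\subset\Omega$, and let $R=2B\setminus\br B$. Suppose that $M_f(Q)\leq K$ for every admissible square $Q\subset R$. Then the following hold.
\begin{enumerate}[\upshape(i)]
\item\label{egg:ring} \textup{(Ring estimate)} We have $m(f(R))\geq c/K$, where $c>0$ depends only on $\theta$.
\item\label{egg:round} \textup{(Round set)} There is an open set $U$ with $B\subset U\subset 2B$ and $E(f(U))\leq H$, where $H=H(K,\theta)\geq2$.
\end{enumerate}
\end{theorem}

\begin{proof}
After a translation and a dilation, $B$ is the unit disk and $R=\{1<|z|<2\}$. Let $N=n_0+1$, with $n_0$ as in Lemma \ref{lem:three}.

\smallskip
\noindent
\textbf{Construction of the polygons.}
Let $\psi$ be a conformal map of $\{1<|w|<\rho\}$ onto $f(R)$ under which the inner boundary components correspond. Then $\Psi=f^{-1}\circ\psi$ is a homeomorphism onto $R$. Moreover, $|\Psi(w)|$ tends to $1$ as $|w|\to1$ and to $2$ as $|w|\to\rho$. Choose $1<\rho_0<\rho_1<\rho$ such that $|\Psi|<1.2$ on $\{|w|=\rho_0\}$ and $|\Psi|>1.8$ on $\{|w|=\rho_1\}$. Consider the pairwise disjoint sectors
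$$\Sigma_j=\left\{te^{i\omega}: \rho_0\leq t\leq\rho_1,\ \frac{2j\pi}{N}\leq\omega\leq\frac{(2j+1)\pi}{N}\right\},\qquad j=1,\dots,N.$$
The sets $\Psi(\Sigma_j)$ are pairwise disjoint closed Jordan regions. Every neighborhood of a closed Jordan region contains a polygon that contains the region. Hence there are pairwise disjoint polygons $P_j\supset\Psi(\Sigma_j)$.

Let $I_j$ and $O_j$ be the images under $\Psi$ of the inner and outer circular sides of $\Sigma_j$. These are arcs in $P_j$ with
\begin{equation}\label{eq:ends}
I_j\subset\{|z|<1.2\}\quad\textrm{and}\quad O_j\subset\{|z|>1.8\}.
\end{equation}
Choose $p_j\in I_j$ and $q_j\in O_j$, and let $\gamma_j$ be a shortest path in $P_j$ from $p_j$ to $q_j$.

\smallskip
\noindent
\textbf{Choice of a square.}
Each $\gamma_j$ has a subarc $\gamma_j'$ that lies in $\{1.4\leq|z|\leq1.6\}$ and joins the two boundary circles of this annulus. Let $T=\gamma_1'\cup\dots\cup\gamma_N'$. The arcs $\gamma_j'$ are pairwise disjoint, have diameter at least $0.2$, and lie in $\br B(0,2)$. So $n(T)\geq N>n_0$.

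By Lemma \ref{lem:three}, three pairwise disjoint subarcs of $T$ pass through an admissible square $Q$ with $\diam Q\leq 0.032$. Since $Q$ meets $T$,
\begin{equation}\label{eq:middle}
Q\subset\{1.3<|z|<1.7\}\subset R.
\end{equation}
A small translation of $Q$ preserves \eqref{eq:middle} and the fact that the three subarcs pass through $Q$. We may therefore assume that the lines containing the marked sides of $Q$ avoid the vertices of all $P_j$ and $\gamma_j$. Let $j$ be the index provided by Lemma \ref{lem:trap}.

\smallskip
\noindent
\textbf{Modulus estimate.}
Let $\Lambda$ be the family of radial segments that join the two circular sides of $\Sigma_j$, and let $\lambda\in\Lambda$. Prolonging $\Psi(\lambda)$ along $I_j$ and $O_j$ gives a path in $P_j$ from $p_j$ to $q_j$. This path has a subpath in $\Gamma(Q)$. By \eqref{eq:ends} and \eqref{eq:middle}, that subpath avoids $I_j\cup O_j$, so it is a subpath of $\Psi(\lambda)$.

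Applying $f$, we see that every path of $\psi(\Lambda)$ has a subpath in $\Gamma(f(Q))$. By \ref{m:basic},
$$K\geq M_f(Q)\geq\Mod\psi(\Lambda)=\frac{\pi}{N\log(\rho_1/\rho_0)}\geq\frac{\pi}{N\, m(f(R))}.$$
This proves \ref{egg:ring} with $c=\pi/N$.

\smallskip
\noindent
\textbf{Construction of the round set.}
Set
$$L=\max_{z\in \br B}|f(z)-f(0)|\quad\textrm{and}\quad l=\dist(f(0),\C\setminus f(2B)).$$
The ring domain $f(R)$ separates $f(0)$ and a point at distance $L$ from $f(0)$, on one side, from a point at distance $l$ from $f(0)$ and $\infty$, on the other. By \ref{egg:ring} and \ref{m:teich}, we have $\tau(l/L)\geq c/K$. Hence $L<Hl$ for some $H\geq2$ that depends only on $K$ and $\theta$. The open set
$$U=B\cup f^{-1}(B(f(0),l))$$
satisfies $B\subset U\subset 2B$ and $B(f(0),l)\subset f(U)\subset B(f(0),Hl)$. This proves \ref{egg:round}.
\end{proof}

\subsection{Completing the proofs}

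\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $S_f(x)\leq t<\infty$. Then $x$ lies in arbitrarily small disks $B$ to which Theorem \ref{thm:egg} applies with the constant $2t$. The resulting sets $U$ contain $x$, have arbitrarily small diameter, and satisfy $E(U)\leq2$ and $E(f(U))\leq H(2t,\theta)$. Thus $E_f(x)\leq H(2t,\theta)$.

It follows that $E_f\leq H(2K,\theta)$ on $\Omega\setminus(A\cup G)$ and that $E_f<\infty$ on $G$. The conclusion now follows from Theorem \ref{thm:eccentric}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:squares} and \ref{thm:two}]
The necessity in Theorem \ref{thm:squares} is a special case of \eqref{eq:geometric}. Conversely, the hypothesis of either theorem gives $S_f\leq K$ everywhere. By Theorem \ref{thm:main} with $A=G=\emptyset$, the map $f$ is $K'$-quasiconformal. It remains to obtain the sharp constants.

Being quasiconformal, $f$ is differentiable with positive Jacobian at almost every point. Let $x$ be such a point and let $D=Df(x)$. The maps $z\mapsto(f(x+tz)-f(x))/t$ converge locally uniformly to $D$ as $t\to0^+$. By \ref{m:rado}, we have $M_D(Q)\leq K$ for every square $Q$ in the case of Theorem \ref{thm:squares}, and for every admissible square $Q$ in the case of Theorem \ref{thm:two}.

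In the first case, take $Q$ with sides parallel to the principal axes of $D$. Then $D(Q)$ is a rectangle with side ratio $\|D\|^2/\det D$, so this ratio is at most $K$. Since $f$ is quasiconformal and its dilatation is at most $K$ almost everywhere, $f$ is $K$-quasiconformal.

In the second case, suppose that $K=1$. For each admissible $Q$, the parallelogram $D(Q)$ then has modulus $1$. A rhombus has modulus $1$ by symmetry, and lengthening one pair of its sides changes the modulus strictly. Hence $D(Q)$ is a rhombus. That is, $|De^{i\omega}|=|De^{i(\omega+\pi/2)}|$ for $\omega=0$ and $\omega=\theta$. Write $|De^{i\omega}|^2=u+v\cos(2\omega-\omega_0)$. We obtain
$$v\cos\omega_0=v\cos(2\theta-\omega_0)=0.$$
Since $0<2\theta<\pi$, this forces $v=0$. Thus $f$ is $1$-quasiconformal, and hence conformal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:infinitesimal}]
Necessity follows from \eqref{eq:geometric}. For sufficiency, suppose that $f$ is not $K$-quasiconformal. By Theorem \ref{thm:squares}, there are a square $Q_1\subset\Omega$ and a number $K_1>K$ with $M_f(Q_1)>K_1$. Then $f$ is not $K_1$-quasiconformal in the interior of $Q_1$.

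Being $K_1$-quasiconformal is a local property. Applying Theorem \ref{thm:squares} in small disks, we therefore find a square $Q_2\subset Q_1$ with $\diam Q_2\leq\frac12\diam Q_1$ and $M_f(Q_2)>K_1$. Repeating this gives nested squares $Q_k$ that shrink to a point $x$ and satisfy $M_f(Q_k)>K_1$. This contradicts the hypothesis at $x$.
\end{proof}

\end{document}
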